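\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}
\newcommand{\GH}{\mathfrak H}
\newcommand{\GS}{\mathfrak S}
\newcommand{\GW}{\mathfrak W}
\newcommand{\CF}{\mathcal F}
\newcommand{\CN}{\mathcal N}
\newcommand{\CR}{\mathcal R}
\newcommand{\CV}{\mathcal V}
\newcommand{\CW}{\mathcal W}
\newcommand{\CG}{\mathcal G}
\newcommand{\CA}{\mathcal A}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{Ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\lip}{Lip}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
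\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Entropy asymptotics for interacting fermions]
{Entropy asymptotics for interacting fermions with a Fermi surface:\\
Widom's formula for Gutzwiller--Jastrow states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Widom's formula, the entanglement entropy of a free Fermi gas in a region
of size $L$ is asymptotic to an explicit geometric constant times
$L^{d-1}\log L$. It has been predicted that this constant does not change
when the particles interact and form a Fermi liquid. We prove the prediction
for the Gutzwiller wave function in the thermodynamic limit, in every
dimension $d\ge2$, at every coupling $0<g<\infty$, and for all R\'enyi
entropies, including the von Neumann entropy. A weak Jastrow factor of finite
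range may be added. The result follows from a comparison between the
interacting and the free entropies which holds for arbitrary regions and
arbitrary Jordan measurable Fermi seas.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Lambda,\Omega\subset\R^d$ be bounded domains, and let
$\chi_\Omega(D)$ be the projection in $L^2(\R^d)$ onto the functions with
momenta in $\Omega$. For free fermions filling the Fermi sea $\Omega$, the
R\'enyi entanglement entropy of order $\alpha>0$ of the region $L\Lambda$
equals $\tr h_\alpha(\chi_{L\Lambda}\chi_\Omega(D)\chi_{L\Lambda})$, where
\begin{equation}\label{h:eq}
h_\alpha(t)=\frac{\log\bigl(t^\alpha+(1-t)^\alpha\bigr)}{1-\alpha},\qquad
h_1(t)=-t\log t-(1-t)\log(1-t).
\end{equation}
Widom's formula states that, as $L\to\infty$,
\begin{equation}\label{widom:eq}
\tr h_\alpha\bigl(\chi_{L\Lambda}\chi_\Omega(D)\chi_{L\Lambda}\bigr)
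=\frac{1+\alpha}{24\alpha}\,\GW\,L^{d-1}\log L+o(L^{d-1}\log L),
\end{equation}
with the coefficient
\begin{equation}\label{gw:eq}
\GW=\frac1{(2\pi)^{d-1}}\int_{\p\Lambda}\int_{\p\Omega}
|\mathbf n_{\p\Lambda}(x)\cdot\mathbf n_{\p\Omega}(k)|\,dS_k\,dS_x ,
\end{equation}
where $\mathbf n$ denotes the unit normals. Our aim is to prove the same
formula, with the same coefficient, for a standard model of an
\textsl{interacting} Fermi liquid.

The trace asymptotics behind \eqref{widom:eq} was conjectured by H. Widom
\cite{Widom}. It was proved for smooth test functions by A.V. Sobolev
\cite{Sob1,Sob2}. D. Gioev and I. Klich \cite{GK} pointed out its meaning for
the entanglement entropy, and H. Leschke, A.V. Sobolev and W. Spitzer
\cite{LSS} established it for the functions \eqref{h:eq}, see also
\cite{Sob3}. Later work deals with periodic potentials on the line
\cite{PfS}, compactly supported potentials \cite{MS}, rougher test functions
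\cite{KL} and semi-classical Schr\"odinger operators \cite{DL,MZ}; see
\cite{PS} for ergodic potentials. All these papers concern Slater
determinants, whose entropy is the trace of a function of a one-particle
operator.

For interacting particles there is no such reduction. B. Swingle \cite{Sw}
and W. Ding, A. Seidel and K. Yang \cite{DSY} argued heuristically that
\eqref{widom:eq} nevertheless holds in a Fermi liquid, so that the leading
term depends on the Fermi surface and not on the strength of the interaction.
Monte Carlo computations for Slater--Jastrow states of small systems gave
instead a coefficient which grows with the interaction \cite{MT}. We are not
aware of a published proof of \eqref{widom:eq} at fixed interaction strength
in dimension $d\ge2$, except for states which reduce directly to free ones,
for instance by a local unitary transformation.

We consider spin-$\frac12$ fermions on a lattice in the state
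\begin{equation}\label{state:eq}
G\Phi,\qquad
G=g^{\sum_x n_{x\up}n_{x\dn}}
\exp\Bigl(-\frac12\sum_{x\ne y}u(x-y)\,n_xn_y\Bigr).
\end{equation}
Here $\Phi$ is the filled Fermi sea, $n_{x\up},n_{x\dn}$ are the occupation
numbers, and $n_x=n_{x\up}+n_{x\dn}$. For $u=0$ this is the wave function of
M.C. Gutzwiller \cite{Gu}, and the second factor is that of R. Jastrow
\cite{Ja}. The state \eqref{state:eq} can be very far from a free one. For
example, in the exactly solvable case $d=1$, $u=0$, at half filling, its
momentum distribution jumps at the Fermi points by $4g/(1+g)^2$ instead of
$1$, see \cite{MV}.

Our main results are Theorems \ref{main:thm} and \ref{compare:thm}. The first
gives Widom's formula for the state \eqref{state:eq} for \textsl{every} $g>0$
and all small $u$. The second compares the interacting and the free entropies
of an arbitrary set, and needs no smoothness of the Fermi surface.

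The difficulty is that $G$ is not unitary and its condition number is
exponential in the volume. Such an operator can change the entropy of a
general state by a volume term, even if it factorizes across the boundary of
the region. The proof has four ingredients:
\begin{itemize}
\item[1.] Removal of all but $O(L^{d-1}\log L)$ entangled one-particle modes,
\item[2.] A representation of $G^2$ as an average over random one-particle
potentials,
\item[3.] A Lee--Yang property, which yields a concentration inequality for
these potentials at every $g>0$,
\item[4.] A delocalisation estimate for the remaining modes.
\end{itemize}
The remaining modes have momenta close to the Fermi surface, so each of them
is spread over many sites and feels only an average of the random potential.
By Steps 3 and 4 this averaging holds with overwhelming probability. As a
result, on these modes $G^2$ is comparable to the second quantization of a
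single non-random matrix, up to a constant and a factor
$\exp o(L^{d-1}\log L)$. Translation invariance forces this matrix to commute
approximately with the Fermi projection, and then it cannot change the
leading term of the entropy.

The free formula \eqref{widom:eq} enters only at the very end. Several other
tools are borrowed. The mode decomposition of a Slater determinant is
standard, see \cite{Kl}. Step 2 is a variant of Hirsch's transformation
\cite{Hi}. The Lee--Yang argument is of the Grace--Walsh--Szeg\H o type, as in
\cite{Ru,BB}. The passage from a zero-free region to a covariance bound
follows \cite{AASV,CLV}. Deriving functional inequalities from covariance
bounds by successive conditioning is an idea of \cite{OR,BD,CE}.

\medskip
\noindent\textbf{Some notational conventions.}
We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_q$ for the
(quasi-)norm of the Schatten class $\GS_q$. Recall that $\|\cdot\|_p^q$ is
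subadditive if $0<q\le\min(p,1)$. For an orthogonal projection $Q$, the
inverse and the determinant of $QWQ$ are taken on $\ran Q$. The constants $C$
may depend on $d,g,u,\Omega$ and on the exponents $\alpha,\beta,q$. They never
depend on the size of the system or on the subsystem. Dependence on further
parameters is shown by a subscript.

\section{Main result}

\subsection{Definitions and main results}
Let $\X_N=(\Z/N\Z)^d$ and $I=\X_N\times\{\up,\dn\}$. Let $\GH=\ell^2(I)$,
with the standard basis $\delta_i$. On the fermionic Fock space $\CF(\GH)$ we
have the operators $a^*(f)$, $a(f)$, $a_i=a(\delta_i)$ and $n_i=a_i^*a_i$.
For an operator $W$ on $\GH$, its second quantization $\Gamma(W)$ maps
$f_1\wedge\dots\wedge f_n$ to $Wf_1\wedge\dots\wedge Wf_n$. For an orthogonal
projection $Q$, the Slater determinant $\Phi_Q$ is the wedge product of an
orthonormal basis of $\ran Q$.

For a function $\sigma$ on $\T^d=(\R/2\pi\Z)^d$, the operator $\sigma(D)$
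multiplies the plane wave $e^{ik\cdot x}$, $k\in(2\pi/N)\Z^d$, by $\sigma(k)$
and acts trivially on the spin. We fix a set $\Omega\subset\T^d$ whose
boundary has measure zero, and put
\[
P=\chi_\Omega(D),\qquad \Psi_N=G\Phi_P .
\]
Here $G$ is given by \eqref{state:eq}, with $g>0$ and a real, even, finitely
supported function $u$ on $\Z^d\setminus\{0\}$. We assume that $N$ exceeds
twice the range of $u$.

Let $A\subset\X_N$ and $B=\X_N\setminus A$. Denote by $|\p A|$ the number of
nearest-neighbour pairs joining $A$ to $B$, and by $\chi$ the projection onto
$\GH_A=\ell^2(A\times\{\up,\dn\})$. Then
$\CF(\GH)=\CF(\GH_A)\otimes\CF(\GH_B)$. For a vector $\Psi\ne0$ let $\rho$ be
the reduced density matrix of $\Psi/\|\Psi\|$ on $\CF(\GH_A)$, and let
\[
S_\alpha(\Psi)=\frac{\log\tr\rho^\alpha}{1-\alpha},\quad\alpha\ne1,
\qquad S_1(\Psi)=-\tr\rho\log\rho .
\]
These numbers are non-increasing in $\alpha$. For a Slater determinant,
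\begin{equation}\label{free:eq}
S_\alpha(\Phi_Q)=\tr h_\alpha(\chi Q\chi).
\end{equation}

By a \textsl{thermodynamic limit} we mean any limit point, as $N\to\infty$,
of the states defined by $\Psi_N/\|\Psi_N\|$ on the local observables. For
such a limit $\omega$ and a finite set $A\subset\Z^d$, let
$S_\alpha(\omega;A)$ be the entropy of its reduced density matrix.

For each $g>0$ a number $u_0(g)>0$, depending only on $g$, is defined in
Section \ref{random:sect}. In the next two theorems we assume that
\begin{equation}\label{small:eq}
\sum_x|u(x)|\le u_0(g).
\end{equation}
In particular, $u=0$ is allowed for every $g>0$.

\begin{thm}\label{main:thm}
Let $d\ge2$. Let $\Lambda,\Omega\subset\R^d$ be bounded Lipschitz domains
such that $\p\Lambda$ is piecewise $C^1$, $\p\Omega$ is piecewise $C^3$, and
$\overline\Omega\subset(-\pi,\pi)^d$. Let $g>0$, let $u$ satisfy
\eqref{small:eq}, and let $\omega$ be a thermodynamic limit. Then for every
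$\alpha>0$,
\begin{equation}\label{main:eq}
S_\alpha(\omega;L\Lambda\cap\Z^d)
=\frac{1+\alpha}{12\alpha}\,\GW\,L^{d-1}\log L+o(L^{d-1}\log L)
\end{equation}
as $L\to\infty$, with $\GW$ given by \eqref{gw:eq}.
\end{thm}

The factor $2$ between \eqref{main:eq} and \eqref{widom:eq} is due to the
spin. Theorem \ref{main:thm} is deduced from the following comparison.

\begin{thm}\label{compare:thm}
Let $d\ge1$, and let $\Omega\subset\T^d$ have boundary of measure zero. Let
$g>0$ and let $u$ satisfy \eqref{small:eq}. Suppose that $\alpha>0$ and
$0<2\beta<\min(\alpha,1)$. Then for every $\eta>0$ there are $C_\eta$ and
$N_\eta$ such that
\begin{equation}\label{compare:eq}
\bigl|S_\alpha(G\Phi_P)-S_\alpha(\Phi_P)\bigr|
\le\eta\,S_\beta(\Phi_P)+C_\eta|\p A|
\end{equation}
for all $N\ge N_\eta$ and all $A\subset\X_N$.
\end{thm}

An upper bound of the right order holds without any smallness condition.

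\begin{thm}\label{upper:thm}
For every $g>0$, every finitely supported $u$, and $\alpha,\beta$ as above,
\[
S_\alpha(G\Phi_P)\le C\bigl(S_\beta(\Phi_P)+|\p A|\bigr).
\]
\end{thm}

\begin{rem}
The free entropy does not change if $\Omega$ is translated or replaced by its
complement. Hence \eqref{main:eq} also holds for the Fermi seas obtained in
this way from those of Theorem \ref{main:thm}.
\end{rem}

\begin{rem}
Theorem \ref{main:thm} determines the distribution of the eigenvalues of the
many-body density matrix $\rho$ on the logarithmic scale. With
$\ell=\frac1{12}\GW L^{d-1}\log L$ it reads
$\log\tr\rho^\alpha=\ell(\alpha^{-1}-\alpha+o(1))$. By Chebyshev's
inequality, the probability weights $\lambda^\alpha/\tr\rho^\alpha$ on the
eigenvalues concentrate at $\log\lambda=-\ell(1+\alpha^{-2}+o(1))$. Therefore
\[
\log\#\{\lambda>e^{-t\ell}\}=\ell\bigl(2\sqrt{t-1}+o(1)\bigr),\qquad t>1 .
\]
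\end{rem}

\begin{rem}
The vector $\Psi_N$ is the ground state of a translation invariant
Hamiltonian with rapidly decaying interactions. Indeed, take smooth functions
$\sigma_\pm\ge0$ which are positive exactly on the exterior ($+$) and on the
interior ($-$) of $\Omega$. Let $a_{ks}$ annihilate the plane wave with
momentum $k$ and spin $s$. Put $c^+_{ks}=Ga_{ks}G^{-1}$,
$c^-_{ks}=Ga^*_{ks}G^{-1}$, and
\[
H=\sum_{k,s,\pm}\sigma_\pm(k)\,(c^\pm_{ks})^*c^\pm_{ks}\ge0 .
\]
If no allowed momentum lies on $\p\Omega$, the kernel of $H$ is spanned by
$\Psi_N$. We make no claim about the ground state of the Hubbard model, for
which \eqref{state:eq} is a trial state. The fully projected case $g=0$,
studied numerically in \cite{ZGV}, and the asymptotics for large $u$ are not
covered either.
\end{rem}

\subsection{Plan of the paper}
In Section \ref{entropy:sect} we remove the weakly entangled modes and prove
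Theorem \ref{upper:thm}. Section \ref{random:sect} introduces the random
potential and establishes its concentration. Section \ref{deloc:sect}
contains the delocalisation estimate. These results are combined in Section
\ref{proof:sect} to prove Theorem \ref{compare:thm}. In Section
\ref{closing:sect} we transfer \eqref{widom:eq} to the lattice and deduce
Theorem \ref{main:thm}.

\section{Estimates for entropies}\label{entropy:sect}

Until the last step of Section \ref{proof:sect} we fix $\alpha\ne1$ and
numbers $\beta,q$ such that
\begin{equation}\label{exponents:eq}
0<2\beta<q<\min(\alpha,1).
\end{equation}

\subsection{Product operators}
By a \textsl{product operator} we mean an operator of the form
$O_A\otimes O_B$. The product of a creation or annihilation operator in $A$
and one in $B$ has this form, since the Jordan--Wigner sign can be absorbed
in one of the factors.

\begin{lem}\label{product:lem}
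Let $\Psi\ne0$.
\begin{enumerate}
\item If $O$ is an invertible product operator, then
\[
|S_\alpha(O\Psi)-S_\alpha(\Psi)|\le C\log\bigl(\|O\|\,\|O^{-1}\|\bigr).
\]
\item If $O_1,O_2$ are product operators and $(1+O_1)(1+O_2)=1$, then
\[
|S_\alpha((1+O_1)\Psi)-S_\alpha(\Psi)|\le C\bigl(\|O_1\|^q+\|O_2\|^q\bigr).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Regard $\Psi$ as a matrix whose rows and columns are labelled by bases of
$\CF(\GH_A)$ and $\CF(\GH_B)$. Then
\[
S_\alpha(\Psi)=\frac{2\alpha}{1-\alpha}
\log\frac{\|\Psi\|_{2\alpha}}{\|\Psi\|_2}.
\]
Let $p\in\{2\alpha,2\}$. For a product operator $O$ we have
$\|O\Psi\|_p\le\|O\|\,\|\Psi\|_p$, and hence
$\|(1+O)\Psi\|_p^q\le(1+\|O\|^q)\|\Psi\|_p^q$. Apply the first bound to
$O^{\pm1}$, and the second to $O_1$ and $O_2$.
\end{proof}

We write
\begin{equation}\label{bonds:eq}
G^2=\prod_{b=\{i,i'\}}\gamma_b^{\,n_in_{i'}} .
\end{equation}
The product runs over \textsl{bonds} of two kinds. The on-site bonds
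$\{(x,\up),(x,\dn)\}$ have the weight $\gamma_b=g^2$. The off-site bonds
$\{(x,s),(y,s')\}$, with $u(x-y)\ne0$, have the weight
$\gamma_b=e^{-2u(x-y)}$. Let $G_0=G_A\otimes G_B$ be obtained from $G$ by
omitting the bonds which join $A$ to $B$. There are at most $C|\p A|$ such
bonds. For each of them the factor $\gamma_b^{\,n_in_{i'}/2}$ and its inverse
have the form $1+c\,n_in_{i'}$ with a bounded number $c$. Thus Lemma
\ref{product:lem}(2) gives
\begin{equation}\label{cut:eq}
|S_\alpha(G\Psi)-S_\alpha(G_0\Psi)|\le C|\p A| .
\end{equation}
Since $G$ and $G_0$ are diagonal, we also have
\begin{equation}\label{cut2:eq}
e^{-C|\p A|}G^2\le G_0^2\le e^{C|\p A|}G^2 .
\end{equation}

Although $\|G_0\|\,\|G_0^{-1}\|$ is huge, conjugation by $G_0$ keeps a single
fermion operator bounded.

\begin{lem}\label{dress:lem}
For $f\in\GH_A$,
\[
\|G_Aa^*(f)G_A^{-1}\|+\|G_Aa(f)G_A^{-1}\|\le C\|f\|,
\]
and the same holds for $B$.
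\end{lem}

\begin{proof}
We have $G_Aa_i^*G_A^{-1}=a_i^*v_i$ and $G_Aa_iG_A^{-1}=a_iv_i^{-1}$, where
$v_i$ is the product of the operators $\gamma_b^{\,n_{i'}/2}$ over the bonds
$b=\{i,i'\}$ inside $A$. Split $I$ into at most $C$ classes so that no bond
joins two points of the same class. It suffices to consider $f$ supported in
one class. Fix the occupation numbers outside this class. On the resulting
invariant subspace the $v_i$ are numbers between $C^{-1}$ and $C$, and the
two operators are $a^*(vf)$ and $a(v^{-1}f)$. Their norms are $\|vf\|$ and
$\|v^{-1}f\|$.
\end{proof}

\subsection{Traces of non-smooth functions}
We extend $h_\alpha$ by zero outside $[0,1]$.

\begin{lem}\label{trace:lem}
Let $\alpha>0$ (the value $1$ is allowed here) and $0<q<\min(\alpha,1)$. For
self-adjoint $T_1,T_2\in\GS_q$,
\[
|\tr h_\alpha(T_1)-\tr h_\alpha(T_2)|\le C\|T_1-T_2\|_q^q .
\]
\end{lem}

\begin{proof}
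Let $n(t;T)$ be the number of eigenvalues of $T$ greater than $t$. Then
$\tr h_\alpha(T)=\int_0^1h_\alpha'(t)\,n(t;T)\,dt$, and
$|h'_\alpha(t)|\le C(t(1-t))^{q-1}$. A self-adjoint rank one perturbation of
norm $s$ changes $n$ by a function $\Delta$ with $|\Delta|\le1$ and
$\int_0^\infty|\Delta|\,dt\le s$. Hence
$\int_0^1|h'_\alpha\Delta|\,dt\le Cs^q$. Now add the terms of the spectral
expansion of $T_2-T_1$ to $T_1$ one at a time. The counting functions
converge to $n(t;T_2)$ for a.e.\ $t$, and Fatou's lemma gives the bound.
\end{proof}

\subsection{Removing the weakly entangled modes}\label{modes:subsect}
Let $e_j$ be an orthonormal basis of $\ran P$ consisting of eigenvectors of
$P\chi P$, with eigenvalues $\nu_j$. Then
\[
e_j=\sqrt{\nu_j}\,\phi_j+\sqrt{1-\nu_j}\,\psi_j ,
\]
where $\phi_j\in\GH_A$ (defined if $\nu_j>0$) and $\psi_j\in\GH_B$ (defined
if $\nu_j<1$) form an orthonormal system. Put
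\[
\mu_j=\min(\nu_j,1-\nu_j),\qquad \CN=\sum_j\mu_j^\beta .
\]
By \eqref{free:eq}, $C^{-1}\CN\le S_\beta(\Phi_P)\le C\CN$.

Fix $\e\in(0,\frac12]$ and let $J=\{j:\mu_j>\e\}$, $M=\#J$. For $j\notin J$
put $e_j'=\phi_j$ if $\nu_j>\frac12$, and $e'_j=\psi_j$ otherwise. We use the
following orthogonal projections:
\begin{itemize}
\item $F$ onto the span of the $e_j'$, $j\notin J$,
\item $\Pi$ onto the span $\CV$ of the $\phi_j$ and $\psi_j$, $j\in J$,
\item $P_0$ onto the span of the $e_j$, $j\in J$,
\item $P_1=\Pi-P_0$ and $P'=F+P_0$.
\end{itemize}
The projections $F$ and $\Pi$ commute with $\chi$, and $F\Pi=0$, $PP_1=0$.

The planes spanned by $\phi_j,\psi_j$, $0<\nu_j<1$, reduce all these
operators. On such a plane the commutator
\[
K=[P,\chi]
\]
satisfies $K^*K=\nu_j(1-\nu_j)$, and if $j\notin J$, then
$(F-P)^2=(P'-P)^2=\mu_j$ there. On the orthogonal complement of the planes we
have $K=\Pi=0$ and $F=P'=P$. Consequently,
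\begin{gather}
M\le\e^{-\beta}\CN,\qquad \|P'-P\|_2^2\le2\e^{1-\beta}\CN,\qquad
\|K\|_2^2\le2\CN,\label{sizes:eq}\\
\|F-P\|_1\le C_\e\CN,\qquad
\|\Pi v\|+\|(F-P)v\|\le C_\e\|Kv\|,\quad v\in\GH.\label{dominate:eq}
\end{gather}

\begin{lem}\label{freeze:lem}
With a constant independent of $\e$,
\[
|S_\alpha(G\Phi_P)-S_\alpha(G_0\Phi_{P'})|
\le C\e^{q/2-\beta}\CN+C|\p A| .
\]
\end{lem}

\begin{proof}
For $j\notin J$ with $\mu_j>0$ let $y_j=(\mu_j/(1-\mu_j))^{1/2}$. Let
$O_j=a^*(\psi_j)a(\phi_j)$ if $e_j'=\phi_j$, and $O_j=a^*(\phi_j)a(\psi_j)$
otherwise. The operator $1+y_jO_j$ replaces the orbital $e_j'$ by a multiple
of $e_j$ and leaves the other orbitals unchanged. Hence $G_0\Phi_P$ is a
non-zero multiple of
\[
\prod_j\bigl(1+y_jG_0O_jG_0^{-1}\bigr)\,G_0\Phi_{P'} .
\]
Since $O_j^2=0$, the inverse of the $j$th factor is $1-y_jG_0O_jG_0^{-1}$. By
Lemma \ref{dress:lem}, $G_0O_jG_0^{-1}$ is a product operator of norm at most
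$C$. Applying Lemma \ref{product:lem}(2) to each factor, we get
\[
|S_\alpha(G_0\Phi_P)-S_\alpha(G_0\Phi_{P'})|
\le C\sum_{j\notin J}y_j^q\le C\e^{q/2-\beta}\CN .
\]
It remains to use \eqref{cut:eq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper:thm}]
Take $\e=\frac12$. Then $P'=F$, so $G_0\Phi_{P'}$ is a product vector and has
zero entropy. Lemma \ref{freeze:lem} gives the result for $\alpha\ne1$. For
$\alpha=1$ use $S_1\le S_{\alpha'}$ with $2\beta<\alpha'<1$.
\end{proof}

\section{Reduction to a random potential}\label{random:sect}

\subsection{The potential}
Let $m\ge1$ be an integer. In \eqref{bonds:eq} replace each on-site bond by
$m$ copies of weight $g^{2/m}$. Arrange the bonds in \textsl{layers}
$l=0,\dots,m$: layer $0$ consists of the off-site bonds, and layer $l\ge1$
consists of the $l$th copies of the on-site bonds. Order the two ends of each
bond in a translation invariant way.

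Let $\xi_b$ be independent standard Gaussian variables, one for each bond,
with expectation $\E_0$. Put
\[
\kappa=\E_0\sin^2\xi_b,\qquad \tau_b=\bigl(|\gamma_b-1|/\kappa\bigr)^{1/2}.
\]
A number $\tau\in(0,\frac12)$, depending only on $g$, will be fixed in the
proof of Lemma \ref{conc:lem}. We choose $m=m(g)$ so large, and $u_0(g)$ in
\eqref{small:eq} so small, that in each layer
\begin{equation}\label{tau:eq}
\sum_{b\ni i}\tau_b^2\le\tau^2\quad\text{for all }i\in I .
\end{equation}
For $b=(i,i')$ define
\[
w_{b,i}=1+\tau_b\sin\xi_b,\qquad
w_{b,i'}=1+\sgn(\gamma_b-1)\,\tau_b\sin\xi_b .
\]
Then $\E_0w_{b,i}=\E_0w_{b,i'}=1$ and $\E_0w_{b,i}w_{b,i'}=\gamma_b$. Let
$W=W(\xi)$ be the diagonal operator on $\GH$ with the entries
$W_i=\prod_{b\ni i}w_{b,i}$. Since $\Gamma(W)=\prod_iW_i^{n_i}$, independence
gives
\begin{equation}\label{hs:eq}
G^2=\E_0\,\Gamma(W).
\end{equation}
There is a number $w>1$, independent of $N$, such that $W(\xi)$ always
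belongs to the set $\CW$ of diagonal operators with $w^{-1}\le W\le w$.

For an orthogonal projection $Q$, denote by $\E_Q$ the expectation with
respect to the probability measure whose density relative to the Gaussian one
is proportional to
\[
\langle\Phi_Q,\Gamma(W)\Phi_Q\rangle=\det(QWQ).
\]
This determinant equals $\det\CA_Q$, where
\begin{equation}\label{ca:eq}
\CA_Q=1+Q(W-1)Q,\qquad w^{-1}\le\CA_Q\le w .
\end{equation}
We have $|\log\det\CA_F-\log\det\CA_P|\le w\|\CA_F-\CA_P\|_1\le C\|F-P\|_1$.
In view of \eqref{dominate:eq},
\begin{equation}\label{density:eq}
\E_Ff\le e^{C_\e\CN}\,\E_Pf\quad\text{for all }f\ge0 .
\end{equation}

\subsection{A Lee--Yang property}
For $V\in\mathbb C^I$ and $\gamma>0$ define
\[
Z_\gamma(V)=\Bigl\langle\Phi_P,\;e^{\sum_iV_in_i}\,
\gamma^{\sum_xn_{x\up}n_{x\dn}}\,\Phi_P\Bigr\rangle .
\]

\begin{lem}\label{ly:lem}
There is a number $\theta>0$, depending only on $g$, with the following
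property. If $\gamma$ lies between $g^2$ and $1$, then $Z_\gamma(V)\ne0$
whenever $|\im V_i|<\theta$ for all $i$. Moreover, for all real $V$,
\begin{equation}\label{hessian:eq}
0\le\p_i\log Z_\gamma(V)\le1,\qquad
\|\nabla^2\log Z_\gamma(V)\|\le8/\theta .
\end{equation}
\end{lem}

\begin{proof}
The points $t_\pm=1\pm\sqrt{1-\gamma}$, for all admissible $\gamma$, form a
compact subset of the half-plane $\re t>0$. Choose a closed disk
$\mathbb D$ in this half-plane which contains them. Choose $\theta$ so that
$e^{i\varphi}\mathbb D$ stays in the half-plane for $|\varphi|\le\theta$.

Let $|\im V_i|<\theta$. Let $z$ be the diagonal operator with the entries
$z_{(x,s)}=t_xe^{V_{(x,s)}}$, where $t_x\in\mathbb D$. Its real part is
positive definite, so
\[
\Bigl\langle\Phi_P,\;e^{\sum_iV_in_i}\prod_xt_x^{\,n_x}\,\Phi_P\Bigr\rangle
=\det(PzP)\ne0 .
\]
The left-hand side is a polynomial of degree at most two in each $t_x$.

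We now use the simplest case of the Grace--Walsh--Szeg\H o theorem: if
$c_0+c_1t+c_2t^2$ has no zeros in $\mathbb D$, then
\begin{equation}\label{grace:eq}
c_0+c_1\frac{t_++t_-}2+c_2t_+t_-=c_0+c_1+\gamma c_2\ne0 .
\end{equation}
Indeed, write the polynomial as $\ell_1(t)\ell_2(t)$ with affine factors. The
left-hand side of \eqref{grace:eq} is
$\frac12(\ell_1(t_+)\ell_2(t_-)+\ell_1(t_-)\ell_2(t_+))$. If it vanished,
then $\ell_1/\ell_2$ would take opposite values at $t_+$ and $t_-$. This is
impossible, since $\ell_1/\ell_2$ maps $\mathbb D$ onto a disk or a point not
containing $0$. Applying \eqref{grace:eq} to the variables $t_x$ one after
another replaces $t_x^{\,n_x}$ by $\gamma^{\,n_{x\up}n_{x\dn}}$. Thus
$Z_\gamma(V)\ne0$.

Now let $V$ be real. The first bound in \eqref{hessian:eq} holds because
$\p_i\log Z_\gamma$ is the mean of $n_i$ under a probability measure. For
$\sigma\in\{\pm1\}^I$ and $|\zeta|<\theta$ put
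$f(\zeta)=(\p_i\log Z_\gamma)(V+\zeta\sigma)$. For every real $t$,
\[
0\ne Z_\gamma(V+\zeta\sigma+t\delta_i)
=Z_\gamma(V+\zeta\sigma)\bigl(1-f(\zeta)+e^tf(\zeta)\bigr).
\]
Hence $f$ omits the ray $(1,\infty)$, and $h=\sqrt{2-f}$ is analytic with
positive real part. By Carath\'eodory's inequality
$|h'(0)|\le2h(0)/\theta$, so $|f'(0)|\le4h(0)^2/\theta\le8/\theta$. With a
suitable choice of the signs this gives
$\sum_{i'}|\p_i\p_{i'}\log Z_\gamma(V)|\le8/\theta$. The Hessian is
symmetric, so its norm obeys the same bound.
\end{proof}

\subsection{Concentration}
We need the following consequence of the Bakry--\'Emery criterion, see
\cite[Sections 4.8, 5.4, 5.7]{BGL}. Suppose that a probability density on
$\R^n$ is proportional to $\exp(-|\xi|^2/2+H(\xi))$, where $H$ is smooth and
$\nabla^2H\le\frac12$. Then for every Lipschitz function $f$,
\begin{equation}\label{be:eq}
\var f\le2\,\E|\nabla f|^2,\qquad \log\E e^{f-\E f}\le(\lip f)^2 .
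\end{equation}

\begin{lem}\label{conc:lem}
For every real Lipschitz function $f$ of $\xi$,
\[
\E_P(f-\E_Pf)^2\le C\,\E_P|\nabla f|^2,\qquad
\log\E_P\,e^{f-\E_Pf}\le C(\lip f)^2 .
\]
\end{lem}

\begin{proof}
Let $\xi^l$ be the collection of the variables in layer $l$. Put
$V^l_i=\sum\log w_{b,i}$, where the sum is over the bonds $b\ni i$ in that
layer. The first two derivatives of $\log w_{b,i}$ are bounded by $C\tau_b$.
By \eqref{tau:eq} and the Cauchy--Schwarz inequality, the Jacobi matrix of
the map $\xi^l\mapsto V^l$ has norm at most $C\tau$. These constants are
absolute.

Integrate out the layers after the $l$th one, as in \eqref{hs:eq}. This shows
that under $\E_P$ the law of $(\xi^0,\dots,\xi^l)$ has a density relative to
the Gaussian measure proportional to $e^{H_l}$, where
\[
H_l=\log Z_\gamma(V^0+\dots+V^l),\qquad \gamma=g^{2(1-l/m)} .
\]
By \eqref{hessian:eq} and the chain rule, the Hessian of $H_l$ in the
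variables $\xi^l$ has norm at most $C(\tau^2/\theta+\tau)$, with an absolute
constant. We fix $\tau$ so that this number is at most $\frac12$. Then the
conditional law of $\xi^l$, given the earlier layers, satisfies
\eqref{be:eq}. Denote the expectation and the covariance for this law by
$\E^l$ and $\cov^l$. The same computation shows that the full Hessian of
$H_l$ has norm at most $C$.

Let $f_m=f$ and $f_{l-1}=\E^lf_l$, so that $f_{-1}=\E_Pf$. For a unit vector
$v$ in the space of the variables $\xi^0,\dots,\xi^{l-1}$,
\[
\p_vf_{l-1}=\E^l\p_vf_l+\cov^l(f_l,\p_vH_l).
\]
The first inequality in \eqref{be:eq}, applied to $f_l$ and to $\p_vH_l$,
bounds the covariance by $C(\E^l|\nabla f_l|^2)^{1/2}$. Therefore
\[
|\nabla f_{l-1}|^2\le C\,\E^l|\nabla f_l|^2 .
\]
The number of layers is fixed, so $\E_P|\nabla f_l|^2\le C\E_P|\nabla f|^2$
and $\lip f_l\le C\lip f$ for all $l$. Write $f-\E_Pf$ as the sum of the
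martingale differences $f_l-f_{l-1}$, and apply \eqref{be:eq} conditionally
to each of them. This gives both claims.
\end{proof}

\section{A delocalisation estimate}\label{deloc:sect}

For an orthogonal projection $Q$ and $W\in\CW$ put
\[
U_Q=Q(QWQ)^{-1}Q=\CA_Q^{-1}Q ,
\]
see \eqref{ca:eq}. The operator $U_QW$ is the projection onto $\ran Q$ which
is orthogonal for the form $\langle v,Wv\rangle$. The resolvent identity
gives
\begin{equation}\label{resolvent:eq}
\begin{split}
U_Q-U_P=\CA_Q^{-1}\bigl[&(Q-P)\bigl(1-(W-1)U_P\bigr)\\
&-Q(W-1)(Q-P)U_P\bigr].
\end{split}
\end{equation}

\begin{lem}\label{tight:lem}
For every $\eta>0$ there are a number $N_\eta$ and a smooth function
$\zeta:\T^d\to[0,1]$, vanishing near $\p\Omega$, such that
\[
\|(1-\zeta(D))O\delta_i\|\le\eta
\]
for all $N\ge N_\eta$, $i\in I$, $W\in\CW$ and $O\in\{1,U_P,WU_P\}$.
\end{lem}

\begin{proof}
Call a bounded family of vectors $v(N,i,W)$ \textsl{localised} if for each
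$\eta>0$ there is an $r$ with the following property: for all large $N$, and
all $i$ and $W$, the part of $v$ at distance greater than $r$ from $i$ has
norm at most $\eta$. The family $\delta_i$ is localised, and multiplication
by $W$ preserves this property.

If $v$ is supported within distance $r$ from $i$, then
\begin{equation}\label{ell1:eq}
\|\sigma(D)v\|\le C_r\|v\|\Bigl(N^{-d}\sum_k|\sigma(k)|^2\Bigr)^{1/2}.
\end{equation}
For Riemann integrable $\sigma$ the last factor tends to the normalized
$L^2$-norm of $\sigma$ as $N\to\infty$. Since $\p\Omega$ has measure zero,
$\chi_\Omega$ is Riemann integrable. Apply \eqref{ell1:eq} to the difference
of $\chi_\Omega$ and a trigonometric polynomial approximating it in $L^2$.
The polynomial gives an operator of finite range, so $P$ also preserves
localised families.

The series
\[
U_P=w^{-1}\sum_{n\ge0}\bigl(P(1-W/w)\bigr)^nP
\]
converges in norm, uniformly in $N$ and $W$. Hence the families $O\delta_i$
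are localised. It remains to apply \eqref{ell1:eq} with $\sigma=1-\zeta$,
where $\zeta=1$ outside a sufficiently small neighbourhood of $\p\Omega$.
\end{proof}

From now on $\e$ is fixed. We call a quantity $Y=Y(N,A)\ge0$
\textsl{negligible} if for every $\eta>0$,
\[
Y\le\eta\,\CN+C_{\e,\eta}|\p A|
\]
for all $A$ and all $N\ge N_{\e,\eta}$. By Young's inequality, if $Y$ is
negligible, then so is $\CN^{1-s}Y^s$ for any $s\in(0,1]$. Define
\begin{equation}\label{ri:eq}
r_i=\Pi(1-WU_F)\delta_i,\qquad \CR=\sup_{W\in\CW}\sum_{i\in I}\|r_i\|^4 .
\end{equation}

\begin{lem}\label{deloc:lem}
The quantity $\CR$ is negligible.
\end{lem}

\begin{proof}
Write $r_i=\Pi\delta_i-\Pi WU_P\delta_i-\Pi W(U_F-U_P)\delta_i$. By
\eqref{resolvent:eq} and \eqref{dominate:eq},
\[
\|r_i\|\le C_\e\sum_O\|KO\delta_i\|,\qquad O\in\{1,U_P,WU_P\}.
\]
Let $\zeta=\zeta(D)$ be as in Lemma \ref{tight:lem}, and split
$K=K(1-\zeta)+K\zeta$. Since $\|K\|\le1$, we have
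$\|K(1-\zeta)O\delta_i\|\le\eta$ and $\|K\zeta O\delta_i\|\le C$. Therefore
\begin{align*}
\sum_i\|KO\delta_i\|^4
&\le C\eta^2\|K(1-\zeta)O\|_2^2+C\|K\zeta O\|_2^2\\
&\le C\eta^2\CN+C\|K\zeta\|_2^2 ,
\end{align*}
where we have used \eqref{sizes:eq}.

Now $K\zeta=[P\zeta,\chi]-P[\zeta,\chi]$, and both $\zeta$ and
$\chi_\Omega\zeta$ are smooth functions. For a smooth $\sigma$ the
convolution kernel $\check\sigma_N$ of $\sigma(D)$ decays rapidly, uniformly
in $N$. Since $\#(A\triangle(A+x))\le C|x|\,|\p A|$, we get
\[
\|[\sigma(D),\chi]\|_2^2
=2\sum_{x\in\X_N}|\check\sigma_N(x)|^2\,\#\bigl(A\triangle(A+x)\bigr)
\le C_\sigma|\p A| .
\]
Thus $\CR\le C_\e(\eta^2\CN+C_\eta|\p A|)$ for $N\ge N_\eta$, and $\eta$ is
arbitrary.
\end{proof}

\section{Proof of Theorem \ref{compare:thm}}\label{proof:sect}

We keep the notation of Subsection \ref{modes:subsect}. In Steps 1--4 we
assume that $\alpha\ne1$ and that \eqref{exponents:eq} holds. By Lemma
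\ref{freeze:lem}, our task is to estimate $S_\alpha(G_0\Phi_{P'})$.

\medskip
\underline{Step 1: compression to the remaining modes.}
Define the isometry
\[
\iota:\CF(\CV)\to\CF(\GH),\qquad \iota v=v\wedge\Phi_F .
\]
Since $F$ and $\Pi$ commute with $\chi$, we have $\CV=\CV_A\oplus\CV_B$, and
$\iota$ is a tensor product of isometries from $\CF(\CV_A)$ and $\CF(\CV_B)$.
(Reordering the factors produces only a sign which depends on the particle
number in $\CV_B$.) Hence
\[
\CG=\iota^*G_0^2\,\iota
\]
is a positive invertible product operator. By the polar decomposition,
$G_0\iota$ equals $\CG^{1/2}$ followed by a product of isometries. As
$\Phi_{P'}=\iota\Phi_{P_0}$ up to a phase, we obtain
\begin{equation}\label{polar:eq}
S_\alpha(G_0\Phi_{P'})=S_\alpha(\CG^{1/2}\Phi_{P_0}).
\end{equation}

For $W\in\CW$ consider on $\CV$ the Schur complement
\[
T=\Pi(W-WU_FW)\Pi .
\]
Its quadratic form is
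\begin{equation}\label{min:eq}
\langle v,Tv\rangle=\min_{f\in\ran F}\langle v-f,W(v-f)\rangle .
\end{equation}
Thus $w^{-1}\le T\le w$. The operator $T$ commutes with $\chi$, because
$W$, $F$ and $\Pi$ do. The Schur formula for Gram determinants gives
$\iota^*\Gamma(W)\iota=\det(FWF)\,\Gamma(T)$. By \eqref{hs:eq},
\begin{equation}\label{average:eq}
\iota^*G^2\iota=c_0\,\E_F\,\Gamma(T),\qquad c_0=\E_0\det(FWF)>0 .
\end{equation}

\medskip
\underline{Step 2: self-averaging.}
Put
\[
\overline T=\E_PT,\qquad f=\|T-\overline T\|_1 .
\]
The operator $\overline T$ also commutes with $\chi$ and satisfies
$w^{-1}\le\overline T\le w$. Differentiating in $W$, we find
$dT=\Pi(1-WU_F)\,dW\,(1-U_FW)\Pi$. In other words, $\p T/\p W_i$ is the rank
one operator $r_ir_i^*$, with $r_i$ from \eqref{ri:eq}. Each $W_i$ depends on
a bounded number of the variables $\xi_b$ and has bounded derivatives, and
each $\xi_b$ enters two of the $W_i$. Hence
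\[
\sum_b\|\p T/\p\xi_b\|_1^2\le C\CR .
\]
In particular, $(\lip f)^2\le C\CR$. Apply the first inequality of Lemma
\ref{conc:lem} to the real and imaginary parts of the matrix entries of $T$.
Since $\dim\CV=2M$, this gives
\begin{equation}\label{variance:eq}
\E_P\|T-\overline T\|_2^2\le C\CR,\qquad \E_Pf\le C(M\CR)^{1/2}.
\end{equation}

Let $c=w^3$ and $Y=\log\E_Fe^{cf}$. For any $t\ge1$ use Jensen's inequality,
then \eqref{density:eq}, and then the second inequality of Lemma
\ref{conc:lem}:
\begin{align*}
Y\le\frac1t\log\E_Fe^{tcf}
&\le\frac{C_\e\CN}t+\frac1t\log\E_Pe^{tcf}\\
&\le\frac{C_\e\CN}t+C(M\CR)^{1/2}+Ct\CR .
\end{align*}
Here $t$ may be taken arbitrarily large. By \eqref{sizes:eq} and Lemma
\ref{deloc:lem}, $Y$ is negligible.

\medskip
\underline{Step 3: replacing $\CG$ by $\Gamma(\overline T)$.}
The eigenvalues $\lambda_n$ of $\overline T^{-1/2}T\,\overline T^{-1/2}$ lie
in $[w^{-2},w^2]$, and $\sum|\lambda_n-1|\le wf$. Hence
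$\sum|\log\lambda_n|\le cf$. The eigenvalues of the second quantization are
products of the $\lambda_n$, so
\[
e^{-cf}\,\Gamma(\overline T)\le\Gamma(T)\le e^{cf}\,\Gamma(\overline T).
\]
Take the expectation $\E_F$, and note that $\E_Fe^{-cf}\ge e^{-Y}$. Together
with \eqref{average:eq} and \eqref{cut2:eq} this yields
\[
c_0e^{-Y-C|\p A|}\,\Gamma(\overline T)\le\CG
\le c_0e^{Y+C|\p A|}\,\Gamma(\overline T).
\]
Therefore the product operator $O=\CG^{1/2}\Gamma(\overline T)^{-1/2}$
satisfies $\log(\|O\|\,\|O^{-1}\|)\le Y+C|\p A|$.

The vector $\Gamma(\overline T)^{1/2}\Phi_{P_0}$ is a multiple of the Slater
determinant associated with the projection
\begin{equation}\label{phat:eq}
\widehat P=\overline T^{1/2}P_0\,(P_0\overline TP_0)^{-1}P_0\,
\overline T^{1/2}.
\end{equation}
By \eqref{polar:eq}, Lemma \ref{product:lem}(1) and \eqref{free:eq},
\begin{equation}\label{step3:eq}
\bigl|S_\alpha(G_0\Phi_{P'})-\tr h_\alpha(\chi\widehat P\chi)\bigr|
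\le C\bigl(Y+|\p A|\bigr).
\end{equation}

\medskip
\underline{Step 4: translation invariance.}
We show that $\widehat P$ is close to $P_0$. Put
$\Theta(T)=(P_0TP_0)^{-1}P_0TP_1$, and let $v\in\ran P_1$. The vector
$U_{P'}Wv$ minimizes $\langle v-y,W(v-y)\rangle$ over
$y\in\ran F\oplus\ran P_0$. Minimize first over the component in $\ran F$ and
use \eqref{min:eq}. This shows that the component of the minimizer in
$\ran P_0$ is $\Theta(T)v$. Thus
\[
\Theta(T)=P_0\,U_{P'}W\,P_1 .
\]

The measure defining $\E_P$ is translation invariant. Hence the operator
$\E_P(U_PW)$ commutes with translations, and so with $P$. Its range lies in
$\ran P$, so it vanishes on $\ran(1-P)$, which contains $\ran P_1$.
Consequently $\E_P\Theta(T)=P_0\,\E_P((U_{P'}-U_P)W)\,P_1$, and by
\eqref{resolvent:eq},
\[
\|\E_P\Theta(T)\|_2\le C\|P'-P\|_2 .
\]
On the set $w^{-1}\le T\le w$ the map $\Theta$ is Lipschitz in the
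Hilbert--Schmidt norm, with a constant depending only on $w$. Using
\eqref{variance:eq}, we obtain
\[
\|P_0\overline TP_1\|_2\le w\|\Theta(\overline T)\|_2
\le C\|P'-P\|_2+C\CR^{1/2}.
\]
The right-hand side of \eqref{phat:eq} is also a Lipschitz function of
$\overline T$ in this sense. It becomes $P_0$ if $\overline T$ is replaced by
$P_0\overline TP_0+P_1\overline TP_1$. Hence, by \eqref{sizes:eq},
\[
\|\widehat P-P_0\|_2^2\le C\e^{1-\beta}\CN+C\CR ,
\]
with $C$ independent of $\e$.

The operator $\chi(\widehat P-P_0)\chi$ has rank at most $M$. Lemma
\ref{trace:lem}, H\"older's inequality and \eqref{sizes:eq} give
\begin{align}
\bigl|\tr h_\alpha(\chi\widehat P\chi)-\tr h_\alpha(\chi P_0\chi)\bigr|
&\le CM^{1-q/2}\|\widehat P-P_0\|_2^q\notag\\
&\le C\e^{q/2-\beta}\CN+C_\e\,\CN^{1-q/2}\CR^{q/2}.\label{step4:eq}
\end{align}
The last term is negligible. Finally,
\begin{equation}\label{tail:eq}
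0\le S_\alpha(\Phi_P)-\tr h_\alpha(\chi P_0\chi)
=\sum_{j\notin J}h_\alpha(\nu_j)\le C\e^{q-\beta}\CN .
\end{equation}

Lemma \ref{freeze:lem} and the estimates \eqref{step3:eq}, \eqref{step4:eq},
\eqref{tail:eq} show that
\[
|S_\alpha(G\Phi_P)-S_\alpha(\Phi_P)|\le C\e^{q/2-\beta}\CN+Y_\e ,
\]
where $C$ is independent of $\e$, and $Y_\e$ is negligible for each fixed
$\e$. Recall that $q/2>\beta$ and $\CN\le CS_\beta(\Phi_P)$. Choosing first
$\e$, and then the small parameter in the definition of a negligible
quantity, we obtain \eqref{compare:eq} for $\alpha\ne1$.

\medskip
\underline{Step 5: the von Neumann entropy.}
Let $\alpha=1$, $\beta<\frac12$ and $\eta>0$. As $s\to0$, the functions
$h_{1\pm s}$ converge to $h_1$ uniformly on $[0,1]$, and they are bounded by
$C(t(1-t))^{3/4}$. Hence one can choose $s>0$ such that $2\beta<1-s$ and
$|h_{1\pm s}-h_1|\le\eta h_\beta$. By \eqref{free:eq},
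\[
|S_{1\pm s}(\Phi_P)-S_1(\Phi_P)|\le\eta S_\beta(\Phi_P).
\]
Since $S_{1+s}(G\Phi_P)\le S_1(G\Phi_P)\le S_{1-s}(G\Phi_P)$, the bound
\eqref{compare:eq} for $\alpha=1\pm s$ implies it for $\alpha=1$, with $2\eta$
in place of $\eta$.
\qed

\section{Closing the asymptotics: proof of Theorem \ref{main:thm}}
\label{closing:sect}

We use the free result in the following form, see \cite{LSS} and
\cite{Sob1,Sob2,Sob3}.

\begin{prop}\label{lss:prop}
Let $d\ge2$, and let $\Lambda,\Omega\subset\R^d$ be bounded Lipschitz domains
with piecewise $C^1$ and piecewise $C^3$ boundaries respectively. Then
\eqref{widom:eq} holds for every $\alpha>0$.
\end{prop}

Let $A_L=L\Lambda\cap\Z^d$, and let $C_L$ be the matrix with the entries
\[
C_L(x,y)=\frac1{(2\pi)^d}\int_\Omega e^{ik\cdot(x-y)}dk,\qquad x,y\in A_L .
\]

\begin{lem}\label{lattice:lem}
Under the conditions of Theorem \ref{main:thm}, for every $\alpha>0$,
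\[
\tr h_\alpha(C_L)
=\frac{1+\alpha}{24\alpha}\,\GW\,L^{d-1}\log L+o(L^{d-1}\log L).
\]
\end{lem}

\begin{proof}
In this proof $Q=\chi_\Omega(D)$ acts in $L^2(\R^d)$. Let $T_1$ and $T_2$ be
the operators on $\ran Q$ with the quadratic forms $\sum_{x\in A_L}|f(x)|^2$
and $\int_{L\Lambda}|f|^2dx$. The non-zero eigenvalues of $T_1$ are those of
$C_L$, and the non-zero eigenvalues of $T_2$ are those of
$\chi_{L\Lambda}Q\chi_{L\Lambda}$.

For $f\in\ran Q$ the Fourier transform of $|f|^2$ is supported in the compact
subset $\overline\Omega-\overline\Omega$ of $(-2\pi,2\pi)^d$. Take a real
even Schwartz function $\vartheta$ such that
$\int\vartheta(x)e^{-ik\cdot x}dx$ equals $1$ on this subset and vanishes
outside $(-2\pi,2\pi)^d$. Then $|f|^2=\vartheta*|f|^2$, and hence
$T_1-T_2=Q\varphi Q$, where
\[
\varphi(y)=\sum_{x\in A_L}\vartheta(y-x)-\int_{L\Lambda}\vartheta(y-x)\,dx .
\]
By the Poisson formula,
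$\sum_{x\in\Z^d}\vartheta(y-x)=1=\int\vartheta\,dx$. So $-\varphi$ is given
by the same expression with the complements of $A_L$ and $L\Lambda$. It
follows that
\[
|\varphi(y)|\le C_n\bigl(1+\dist(y,L\p\Lambda)\bigr)^{-n}
\quad\text{for every }n .
\]

Let $0<q<\min(\alpha,1)$. For a unit cube $\mathcal C$ the operator
$\chi_{\mathcal C}Q$ belongs to $\GS_q$, see \cite[Theorem 11.1]{BS}, and its
quasi-norm does not depend on the position of the cube. Summing over a tiling
by unit cubes, we get
\[
\|T_1-T_2\|_q^q\le C\sum_{\mathcal C}\sup_{\mathcal C}|\varphi|^q
\le C_\Lambda L^{d-1}.
\]
The claim now follows from Lemma \ref{trace:lem} and Proposition
\ref{lss:prop}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:thm}]
Fix $\beta$ with $0<2\beta<\min(\alpha,1)$, and $\eta>0$. For fixed $L$ apply
Theorem \ref{compare:thm} to $A=A_L$, and let $N\to\infty$ along a sequence
defining $\omega$. The reduced density matrices act in a space of fixed
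finite dimension, so $S_\alpha(\Psi_N)\to S_\alpha(\omega;A_L)$. The entries
of $\chi P\chi$ are Riemann sums, so $\chi P\chi\to C_L\oplus C_L$. Since
$|\p A_L|\le C_\Lambda L^{d-1}$, we obtain
\[
\bigl|S_\alpha(\omega;A_L)-2\tr h_\alpha(C_L)\bigr|
\le2\eta\tr h_\beta(C_L)+C_{\eta,\Lambda}L^{d-1}.
\]
By Lemma \ref{lattice:lem}, used for both $\alpha$ and $\beta$,
\[
\limsup_{L\to\infty}\Bigl|\frac{S_\alpha(\omega;A_L)}{L^{d-1}\log L}
-\frac{1+\alpha}{12\alpha}\,\GW\Bigr|
\le\eta\,\frac{1+\beta}{12\beta}\,\GW .
\]
Letting $\eta\to0$ gives \eqref{main:eq}.
\end{proof}

\end{document}
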